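\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Xtri}{X^\square_{\rm tri}}
\newcommand{\gt}{\widetilde{\mathfrak g}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zt}{\widetilde Z}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
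\newtheorem{rema}[theo]{Remark}

\title{Connectedness and classicality on eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x$ be an overconvergent $p$-adic eigensystem of finite slope and classical weight on a definite unitary group split at $p$. We show that $x$ is classical as soon as its Galois representation is irreducible and de Rham at $p$. This proves the classicality conjecture of Breuil, Hellmann and Schraen in every dimension. Nothing is assumed about $p$, the tame level, the residual representation or the Frobenius eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number. Our subject is the problem of reading off from its Galois representation whether a $p$-adic eigensystem of finite slope is classical.

We consider a CM field $F$, its maximal totally real subfield $F^+$, and the unitary group $G$ of a totally definite hermitian space of dimension $n\geq 2$ over $F$. We assume that every place in the set $S_p$ of $p$-adic places of $F^+$ splits in $F$. A tame level $U^p=\prod_vU_v$ determines an eigenvariety $Y(U^p)$ (\cite{Em}). Its points are pairs $x=(\rho,\delta)$, where $\rho$ is a semi-simple $n$-dimensional representation of ${\rm Gal}(\overline F/F)$ over $\overline\Q_p$ and $\delta=(\delta_{v,i})$ is a character of the diagonal torus of $\prod_{v\in S_p}\GL_n(F_v^+)$. We normalize $\delta$ as a trianguline parameter, that is, we undo the shift $\imath_v$ of \cite[\S3.1]{BHS2}. We call $x$ \emph{strictly dominant} if $\delta$ is locally algebraic of weights $k_{\tau,1}>\dots>k_{\tau,n}$ for all embeddings $\tau$. Such a point is \emph{classical} if there is an automorphic representation $\pi$ of $G$ of the corresponding weight, with Galois representation $\rho$ and with $U^p$-fixed vectors, such that the smooth part of $\imath(\delta)$ occurs in the Jacquet module of $\pi_p$ (see \cite[Prop.3.4]{BHS2}).

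Breuil, Hellmann and Schraen conjectured that crystalline strictly dominant points are classical (\cite[Conj.3.6]{BHS2}). They state this for $p>2$, for $G$ quasi-split at the finite places and for $\overline\rho$ absolutely irreducible, and they suggest that the first two conditions are superfluous and that de Rham should suffice (\cite[Rem.3.7]{BHS2}). The model is Kisin's theorem on the eigencurve (\cite{Ki}). Noncritical points were treated by Chenevier (\cite{Ch1}). In \cite{BHS2} the conjecture is proved under the Taylor--Wiles hypotheses, when the Frobenius eigenvalues are sufficiently generic and the Weyl group element of $x$ is a product of distinct simple reflections. The last restriction was removed in \cite[Th.1.1]{BHS3}, which still assumes:
\begin{enumerate}
\item[(i)] $p>2$, $F/F^+$ is unramified, $G$ is quasi-split at all finite places and $U_v$ is hyperspecial at inert places;
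\item[(ii)] $\overline\rho({\rm Gal}(\overline F/F(\zeta_p)))$ is adequate;
\item[(iii)] $\rho$ is crystalline and its Frobenius eigenvalues satisfy $\varphi_{v,i}\varphi_{v,j}^{-1}\notin\{1,q_v\}$ for $i\neq j$.
\end{enumerate}
The local model of \cite{BHS3} has since been extended in several directions (\cite{Wu}, \cite{He}, \cite{Qi}). For $\GL_2$, geometric methods give classicality for all irreducible $\rho$, even in infinite slope (\cite{Pa2}, \cite{Ji}).

We remove all of (i), (ii) and (iii).

\begin{theo}[Th. \ref{main}]\label{mainintro}
Let $x=(\rho,\delta)\in Y(U^p)$ be strictly dominant. If $\rho$ is irreducible and de Rham at the places dividing $p$, then $x$ is classical. In particular \cite[Conj.3.6]{BHS2} holds.
\end{theo}

Irreducibility cannot be dropped (Remark \ref{counter}). Note also that the theorem concerns eigensystems: by \cite{HHS}, the eigenspace of a classical point can contain nonclassical forms. Most of the work goes into the following statement, in which $\delta$ need not be dominant.

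\begin{theo}[Th. \ref{automorphy}]\label{autintro}
Let $(\rho,\delta)\in Y(U^p)$. If $\rho$ is irreducible and de Rham with regular Hodge--Tate weights, then $\rho$ comes from a cuspidal automorphic representation of $\GL_n(\mathbb A_F)$.
\end{theo}

To pass between $G$ and $\GL_n$ we use \cite{La} when $F$, $G$ and $U^p$ are as in (i). In general we use the endoscopic classification for generic parameters (\cite{KMSW}; see \cite{HD} for the weighted fundamental lemma on which it rests). This only enters in \S\ref{end}.

We now describe the proof. There are two obstacles. When Frobenius eigenvalues coincide, $\delta$ does not determine a triangulation and the local model of \cite{BHS3} does not apply. When $\rho$ is induced, for instance from a subfield of $F(\zeta_{p^\infty})$, Taylor--Wiles primes need not kill the dual Selmer group, even in characteristic $0$.

We first replace $\rho$ by a base change of $\rho\otimes{\rm Ind}\,\psi$, where $\psi$ is chosen so that the Hodge--Tate weights and the Frobenius eigenvalues are ordered in incompatible ways. Both difficulties are then confined to a locus of large codimension in weight space (\S\ref{good}). We patch at $x$, allowing ourselves to add auxiliary primes as the argument proceeds (\S\ref{patching}). A connectedness theorem shows that the patched eigenvariety contains a whole connected component of its Galois counterpart, and in particular a semi-stable point $y$ with distinct Frobenius eigenvalues (\S\ref{conn}). The point $y$ may still be induced and highly critical. However, the points of small codimension provide equations for Fontaine's operator along the walls of weight space, and these equations specialize to $y$ (\S\ref{walls}). An induction along $\GL_1\subset\GL_2\subset\cdots$ then shows that $y$ is classical (\S\ref{ladder}).

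Several ideas are borrowed. Patching with ultrafilters at a nonmaximal prime is due to Pan (\cite{Pa1}) and Newton--Thorne (\cite{NT}), following Scholze, and our auxiliary primes are ultraprimes in the sense of Sweeting (\cite{Sw}). Propagating automorphy by connectedness is the method of Skinner--Wiles (\cite{SW}), and tensoring with an induced character is a device of Harris (\cite{Ha}). The variety $X$ of \S\ref{recoll} and the comparison of generic ranks at companion points come from \cite{BHS3}. Patched modules are viewed as a functor on category $\Oc$ in \cite{HHS}.

Our notation is as follows. We write $\Gc_K$ for the absolute Galois group of a field $K$ and $\varepsilon$ for the cyclotomic character, of Hodge--Tate weight $1$. The coefficient field $L$ is a finite extension of $\Q_p$, which we enlarge without comment. The characters $z^{\bf k}$ and $\unr(a)$, the rank one modules $\Rc_A(\delta)$ over the Robba ring and the trianguline variety $\Xtri$ are as in \cite{BHS2}. A morphism of schemes is \emph{regular} if it is flat with geometrically regular fibers.

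\section{Semi-stable points on the trianguline variety}

We construct a scheme of triangulations and study it with no hypothesis on the Frobenius eigenvalues.

\subsection{Recollections}\label{recoll}

We recall the variety which serves as a local model in \cite{BHS3}.

Let $\gt$ be the smooth $L$-variety of pairs $(\nu,\Fc_\bullet)$, where $\nu\in\mathfrak{gl}_n$ and $\Fc_1\subset\dots\subset\Fc_n$ is a complete $\nu$-stable flag. Let $X$ be the variety obtained by adding a second $\nu$-stable flag $\Hc^1\supset\dots\supset\Hc^n$. We write $h_i$ for the eigenvalue of $\nu$ on $\Fc_i/\Fc_{i-1}$ and set:
$$h_{ij}:=h_i-h_j,\qquad \Theta_i:=\prod_{l\neq i}(\nu-h_l).$$
Where the $h_i$ are distinct, $\nu$ has eigenlines $\ell_1,\dots,\ell_n$ and $\Hc^c=\bigoplus_{w(i)\geq c}\ell_i$ for a unique $w\in\mathfrak S_n$. We call the relative position of these two flags \emph{position $w$}, and we let $X_w$ be the closure of this locus. (Our $X_1$ is the $X_{w_0}$ of \cite{BHS3}.) The map $X_w\to\gt$ is an isomorphism where the $h_i$ are distinct. By \cite[\S2.3]{BHS3}, $X_w$ is normal and $(h_1,\dots,h_n):X_w\to\mathbb A^n$ is flat.

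\begin{lemm}\label{rankone}
Let $i<j$ with $w(i)<w(j)$, and let $w':=w\circ(i\,j)$. The divisors $h_{ij}=0$ on $X_w$ and on $X_{w'}$ are generically reduced. Each generic point of the second is a generic point of the first, and $\ker(\nu-h_i)$ is a line there. At the other generic points of the first we have $\Theta_i=0$.
\end{lemm}
\begin{proof}
By flatness, $h_i=h_j$ is the only coincidence of eigenvalues at these generic points. Splitting off the other eigenlines, we may assume that $n=2$, $\Fc_1=(1:0)$, $\nu=\left(\begin{smallmatrix}h_1&u\\0&h_2\end{smallmatrix}\right)$ and $\Hc^2=(a:b)$. Then $X_{w'}$ is given by $b=0$ and $X_w$ by $h_{12}a+ub=0$, and the lemma is clear.
\end{proof}

\subsection{The scheme of triangulations}\label{tri}

We describe the triangulations of the deformations of a semi-stable representation.

Let $K/\Q_p$ have degree $d$ and let $\Sigma$ be its set of embeddings in $L$. Let $r:\Gc_K\to\GL_n(L)$ be semi-stable of weights $k_{\tau,1}>\dots>k_{\tau,n}$, and fix an ordering $\varphi_1,\dots,\varphi_n$ of the Frobenius eigenvalues on $\WD(r)$. Let $r_A$ be a lift of $r$ to a local artinian $L$-algebra. For each $\tau$ we have a free $A$-module $D_{{\rm pdR},\tau}(r_A)$ with Fontaine's operator $\nu_\tau$ and the Hodge flag $\Hc_\tau^c={\rm Fil}^{-k_{\tau,c}}$ (\cite[\S\S3.1, 3.2]{BHS3}). The Sen weight lifting $k_{\tau,c}$ is $k_{\tau,c}$ plus the eigenvalue of $\nu_\tau$ on $\Hc^c_\tau/\Hc^{c+1}_\tau$. Let $R_r$ pro-represent the lifts $r_A$ together with bases of all the $D_{{\rm pdR},\tau}(r_A)$. Let $R_\chi$ pro-represent the deformations $(\chi_i)$ of the characters $(\unr(\varphi_i))$ of $K^\times$, and let $h_{\tau,i}\in R_\chi$ be the $\tau$-weight of $\chi_i$.

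The successive extensions of the $(\varphi,\Gamma_K)$-modules $\Rc_L(\unr(\varphi_i))[1/t]$ form an abelian category. On it, each $D_{{\rm pdR},\tau}$ is an exact functor sending simple objects to lines. These functors are pro-represented by the same projective object, and we identify them. The category is thus that of finite dimensional discrete modules over their endomorphism algebra $\Lambda$, which contains the $\nu_\tau$. Since $H^1(\Rc_L)\to H^1(\Rc_L[1/t])$ is bijective, $\chi_i\mapsto\Rc_A(\chi_i)[1/t]$ identifies the deformations of $\unr(\varphi_i)$ with those of the corresponding character of $\Lambda$. We thus view $\chi_i$ also as a character of $\Lambda$, and $\chi_i(\nu_\tau)=h_{\tau,i}$.

The universal lift makes $R_r^n$ a $\Lambda$-module. We let $Z_r$ be the projective $R_r$-scheme of $\Lambda$-stable complete flags $\Fc_\bullet$ whose $i$-th graded piece deforms $\unr(\varphi_i)$. Its points over $A$ are triangulations of $D_{\rm rig}(r_A)[1/t]$. It comes with a morphism $(\nu_\tau,\Fc_\bullet,\Hc^\bullet_\tau)_\tau:Z_r\to X^\Sigma$ and a proper morphism:
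$$\pi:Z_r\longrightarrow\Spec(R_r\widehat\otimes R_\chi).$$
We call a point of the target \emph{separated} if the characters $\chi_i$ of $\Lambda$ are pairwise distinct there. This holds if the $h_{\tau,i}$ are distinct for one $\tau$, or if the values of the $\chi_i$ at a uniformizer are distinct.

\begin{prop}\label{local}
(i) The map $\pi$ is a closed immersion above the separated locus.\\
(ii) The completed local ring of $Z_r$ at a closed point is that of $\Spec R^\flat\times_{\gt^\Sigma}X^\Sigma$, where $R^\flat$ is a power series ring in $n^2(1+d)+d\frac{n(n+1)}2$ variables which is formally smooth over $\gt^{\Sigma\setminus\{\tau\}}$ for every $\tau$.\\
(iii) If $(r,\delta)\in\Xtri$ and the $\delta_i\unr(\varphi_i)^{-1}$ are algebraic, then the formal germ of $\Xtri$ at $(r,\delta)$ (untwisted by these algebraic characters, and with bases added) lies in the scheme-theoretic image of $\pi$.
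\end{prop}
\begin{proof}
(i) Near a separated point some $\lambda\in\Lambda$ has distinct eigenvalues $\chi_i(\lambda)$, and its eigenlines determine the flag. So $\pi$ is a proper monomorphism there.

(ii) Let $D_\bullet$ be the given triangulation of $D:=D_{\rm rig}(r)[1/t]$, and consider the functor of deformations of $(D,D_\bullet)$ with bases of the $D_{{\rm pdR},\tau}$. For $\eta$ unramified, $\Rc_L(\eta)[1/t]$ has Euler characteristic $-d$, and its $H^2$ is $\varinjlim_kH^2(t^{-k}\Rc_L(\eta))=0$. Hence this functor is formally smooth of dimension $dn^2+d\frac{n(n+1)}2$. A deformation of $D_{\rm rig}(r)$ amounts to a deformation of $D$ together with $\nu_\tau$-stable lifts of the Hodge flags (\cite[\S\S3.2, 3.5]{BHS3}; no genericity is needed here). Adding $n^2$ variables for the framing of $r$ gives $R^\flat$ and the fiber product.

Smoothness over $\gt^{\Sigma\setminus\{\tau\}}$ is now a surjectivity on tangent spaces. By d\'evissage and the vanishing of $H^2$, it is enough to prove that:
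$$H^1(\Rc_L(\eta)[1/t])\longrightarrow\bigoplus_{\tau'\neq\tau}H^1(\Gc_K,B_{\rm dR}\otimes_{K,\tau'}L)$$
is surjective for $\eta$ unramified. Let $D':=\Rc_L(\eta z^{\bf m})$ with $m_\tau=0$ and $m_{\tau'}=1$ for $\tau'\ne\tau$. The $B$-pair of $D'$ gives an exact sequence (\cite{Na}):
$$H^1(D'[1/t])\oplus H^1(\Gc_K,W^+_{\rm dR}(D'))\longrightarrow H^1(\Gc_K,W_{\rm dR}(D'))\longrightarrow H^2(D').$$
We have $H^2(D')=0$ because $m_\tau=0$ (\cite[Prop.6.2.8]{KPX}), and $H^1(\Gc_K,tB^+_{\rm dR})=0$. The surjectivity follows.

(iii) By \cite[Cor.6.3.10]{KPX} there is a proper birational map $X'\to\Xtri$ over which $D_{\rm rig}[1/t]$ has a triangulation with the universal parameter. So the germ of $X'$ at any point $x'$ above $(r,\delta)$ maps to $Z_r$. As $\Xtri$ is reduced, its completed local ring embeds in $\prod_{x'}\widehat\Oc_{X',x'}$ by the theorem on formal functions.
\end{proof}

\subsection{Separating the Frobenius eigenvalues}

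We show that $Z_r$ is connected and contains separated semi-stable points.

\begin{lemm}\label{arc}
Assume $Z_r\neq\emptyset$.\\
(i) The closed fiber of $Z_r$ is geometrically connected.\\
(ii) Let $r=\bigoplus_ar_a$ be any decomposition. There is a point of $Z_r$ over $L[[s]]$ which lies above a direct sum of deformations of the $r_a$, has $\nu_\tau=0$ for all $\tau$, and is generically separated.
\end{lemm}
\begin{proof}
Write $\WD(r)=(V,\Phi,N)$ and let $\Phi=\Phi_{\rm ss}\Phi_{\rm u}$ be the Jordan decomposition. The reduced closed fiber is the variety $\mathcal B$ of $(\Phi,N)$-stable flags with successive eigenvalues $\varphi_1,\dots,\varphi_n$. Let $\mathcal B_{\rm ss}$ be the analogous variety for $(\Phi_{\rm ss},N)$. We call \emph{segments} the indecomposable summands of $(V,\Phi_{\rm ss},N)$.

(i) We follow Spaltenstein's argument for Springer fibers. The first line of a flag in $\mathcal B_{\rm ss}$ lies in $V':=\ker N\cap\ker(\Phi_{\rm ss}-\varphi_1)$. The automorphisms of $(V,\Phi_{\rm ss},N)$ act on $V'$ through the full stabilizer of the filtration $(V'\cap{\rm im}\,N^j)_j$. The image of $\mathcal B_{\rm ss}$ in $\mathbb P(V')$ is closed and invariant, hence is a linear subspace. The fibers are connected by induction on $n$, so $\mathcal B_{\rm ss}$ is connected. Now $\mathcal B$ is the fixed locus of the additive group generated by $\Phi_{\rm u}$, and the fixed locus of a connected unipotent group on a connected projective variety is connected (\cite{Ho}).

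(ii) The torus which rescales the segments has a fixed point on $\mathcal B_{\rm ss}$. Hence:
\begin{equation}\label{shuffle}
(\varphi_1,\dots,\varphi_n)\text{ is a shuffle of the ordered segments.}
\end{equation}
Rescaling $\Phi_{\rm ss}$ on the segments of the $\WD(r_a)$, we get an operator $\Phi'$ with distinct eigenvalues. Set $\Phi(s):=(1-s)\Phi+s\Phi'$. After replacing $L[[s]]$ by a finite extension, $(V,\Phi(s),N)$ is generically a sum of segments with $n$ distinct eigenvalues. These segments specialize to those of $(V,\Phi_{\rm ss},N)$, as one sees on the spaces $\ker N\cap{\rm im}\,N^j$. The shuffle (\ref{shuffle}) therefore defines a stable flag over $L((s))$, which extends over $L[[s]]$ and reduces into $\mathcal B$. We keep the Hodge filtration constant. Modulo $s^k$ we obtain a successive extension of admissible filtered $(\varphi,N)$-modules, hence a semi-stable deformation of $r$. It has the required properties.
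\end{proof}

\section{Patching at a point of characteristic zero}\label{patching}

We attach a deformation ring and an exact functor to every finite set of auxiliary primes. No Selmer group is required to vanish.

\subsection{The global setting}\label{setting}

We fix the hypotheses of \S\ref{patching} and \S\ref{mixedsec}. They will be arranged in \S\ref{end}.

We choose a place of $F$ above each split place $v$ of $F^+$ and write $\rho_v$ for the restriction of $\rho$ there. We let $\Sigma=\coprod_{v\in S_p}\Sigma_v$ be the set of embeddings of $F^+$ in $L$. For $(\rho,\delta)\in Y(U^p)$, let $\Gamma^0\subset\Gc_F$ be the inverse image of the neutral component of the Zariski closure of $\rho(\Gc_F)$, and let $\Gamma':=\Gamma^0\cap\ker\varepsilon$. We assume:
\begin{enumerate}
\item[(a)] $F/F^+$ is unramified, $G$ is quasi-split at all finite places, and $U^p$ is sufficiently small and hyperspecial outside a finite set $S\supset S_p$ of split places;
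\item[(b)] $\rho$ is absolutely irreducible, and for $v\in S_p$ the decomposition group lies in $\Gamma^0$ and $\rho_v$ is semi-stable of weights $k_{\tau,1}>\dots>k_{\tau,n}$.
\end{enumerate}
By \cite[Th.6.3.13]{KPX} and \cite[Prop.2.9]{BHS1}, $\delta_{v,i}$ is the product of $\unr(\varphi_{v,i})$ and an algebraic character of weights $k_{\tau,w_\tau(i)}$, for some $w\in\mathfrak S_n^\Sigma$ and some ordering $(\varphi_{v,i})_i$ of the Frobenius eigenvalues. We apply \S\ref{tri} to these orderings. Being a limit of automorphic representations, $\rho$ has sign $+1$ (\cite{BC}). It thus extends to a homomorphism from $\Gc_{F^+}$ to the group $\mathscr G_n$ of \cite{CHT}, and complex conjugations have $\frac{n(n-1)}2$-dimensional invariants on $\ad\rho$.

\begin{lemm}\label{image}
The groups $\rho(\Gamma^0)$ and $\rho(\Gamma')$ span the same algebra $\mathfrak d$, which is a full block diagonal algebra. The elements with distinct eigenvalues are dense in $\rho(\Gamma')$.
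\end{lemm}
\begin{proof}
Let $H\supset H'$ be the Zariski closures of the images of $\Gc_F$ and $\Gc_{F(\zeta_{p^\infty})}$. The group $H$ is reductive and $H/H'$ is commutative. An $H$-stable complement of ${\rm Lie}\,H'$ in ${\rm Lie}\,H$ is thus fixed by $H$, so consists of scalars. Hence every nonempty open subset of $\rho(\Gamma')$ is Zariski-dense in $H^0$ modulo scalars. By Sen's theorem $H^0$ contains elements with distinct eigenvalues. In particular $\rho|_{H^0}$ is multiplicity free, and the lemma follows.
\end{proof}

\subsection{Patched Galois groups}

We define the groups $\Gamma_Q$ and show how to kill dual Selmer groups at prescribed points.

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and ``almost all $N$'' refer to it. An \emph{auxiliary prime} $q$ is a sequence of split places $q_N\notin S$ of $F^+$, with chosen Frobenius elements and generators of tame inertia, such that the norm of $q_N$ tends to $1$ in $\Z_p$ and $\lim\rho({\rm Frob}_{q_N})$ has distinct eigenvalues $\alpha_{q,1},\dots,\alpha_{q,n}$.

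Let $Q$ be a finite set of auxiliary primes, distinct for almost all $N$. Fix a finite Galois extension $F_0/F^+$, unramified outside $S$ and containing $F(\zeta_{2p})$, such that $\rho(\Gc_{F_0})$ is pro-$p$. Let $G_N\supset P_N$ be the Galois groups, over $F^+$ and over $F_0$, of the maximal pro-$p$ extension of $F_0$ unramified outside $S\cup Q_N$. The number of generators of $P_N$ is bounded. So if $P_N^{(k)}$ is its Frattini series, the ultraproduct of the $G_N/P_N^{(k)}$ is a finite group. We let $\Gamma_Q$ be the inverse limit over $k$ of these groups.

The profinite group $\Gamma_Q$ is finitely generated and carries $\rho$ and $\varepsilon$. We denote by $\Gamma_Q^0$ and $\Gamma'_Q$ the subgroups corresponding to $\Gamma^0$ and $\Gamma'$. It receives maps from $\Gc_{F_v^+}$ for $v\in S$, and from the commutative group $D_q:=\Z_p\times\widehat\Z$ (inertia and Frobenius) for $q\in Q$. The kernel of $\Gamma_{Q\cup\{q\}}\twoheadrightarrow\Gamma_Q$ is normally generated by inertia at $q$.

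For a $\Gamma_Q$-module $W$, let $H^i_S(W)$ be the cohomology of the mapping fiber of $C^\bullet(\Gamma_Q,W)\to\bigoplus_{v\in S}C^\bullet(\Gc_{F_v^+},W)$, and set:
$$\Sel_Q(W):=\ker\Big(H^1(\Gamma_Q,W^\vee(1))\to\bigoplus_{q\in Q}H^1(D_q,W^\vee(1))\Big).$$
If $W$ is finite dimensional over $L$ and $H^0(\Gamma_Q,W^\vee(1))=0$, then:
\begin{gather}
\dim H^1_S(W)=\dim\Sel_Q(W)+\sum_{q\in Q}\dim(W^\vee)^{D_q}-\sum_{v\mid\infty}\dim W^{c_v},\label{GW}\\
\dim\ker\Big(H^2_S(W)\to\bigoplus_{q\in Q}H^2(D_q,W)\Big)\leq\dim\Sel_Q(W).\label{PT}
\end{gather}
Indeed, let $W_m$ be the reduction modulo $p^m$ of a lattice. A cocycle with values in $W_m$, or a solution of a given embedding problem with kernel $W_m$, factors through $G_N/P_N^{(k)}$ with $k$ independent of $N$. Hence the map from $H^i(\Gamma_Q,W_m)$ to the ultraproduct of the $H^i(\Gc_{F^+,S\cup Q_N},W_m)$ is bijective for $i\le1$ and injective for $i=2$. We apply the Greenberg--Wiles formula and Poitou--Tate duality to $W_m$ and let $m\to\infty$. For $p=2$ the real places only add a bounded error.

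Let $R_Q$ be the ring of deformations of $\rho:\Gamma_Q\to\mathscr G_n(L)$ to artinian $L$-algebras, with fixed multiplier, with framings at $S$ and with bases of the $D_{{\rm pdR},\tau}$. It is a power series ring in $n^2(|S|+|\Sigma|)$ \emph{framing variables} over the unframed ring. Let $R^p$ be the completed tensor product of the lifting rings of the $\rho_v$, $v\in S\setminus S_p$. It is generically regular and equidimensional of dimension $n^2|S\setminus S_p|$ (\cite[\S1.3]{BLGGT}). Set $R^{\rm loc}:=R^p\widehat\otimes\widehat\bigotimes_{v\in S_p}R_{\rho_v}$. Every lift of $\rho|_{D_q}$ is a sum of characters, so is unobstructed. The obstructions relative to $R^{\rm loc}$ therefore lie in the kernel (\ref{PT}), and we get as usual:
\begin{equation}\label{pres}
R_Q\cong R^{\rm loc}[[x_1,\dots,x_{g_Q+r}]]/(f_1,\dots,f_r),\qquad g_Q:=n|Q|-|\Sigma|\tfrac{n(n-1)}2,
\end{equation}
with $r=\dim\Sel_Q(\ad\rho)$.

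\begin{prop}\label{TW}
(i) There is a set $Q$ with the following property: any family of lifts $\widetilde\rho_v$ ($v\in S$) over $L[[s]]$, with $\widetilde\rho_v\rho_v^{-1}$ valued in $1+s\mathfrak d[[s]]$, comes from an $L[[s]]$-point of $R_Q$.\\
(ii) Let $Q$ be arbitrary and let $y\in\Spec R_Q$ be such that $\rho_y|_{\Gamma'_Q}$ is absolutely irreducible. There is $Q'\supset Q$ such that the matrix $(\partial f_i/\partial x_j)$ of the presentation (\ref{pres}) of $R_{Q'}$ has rank $r$ at $y$.
\end{prop}
\begin{proof}
In case (i), let $B:=L$, $\rho_B:=\rho$ and $W:=\mathfrak d$. In case (ii), the hypothesis is open, so we may specialize $y$ to a point of dimension $\leq 1$. Normalizing its closure gives a deformation $\rho_B$ over $B=L$ or $L[[s]]$, and we let $W:=\ad\rho_B\otimes{\rm Frac}\,B$. In both cases $W$ is self-dual for the trace form. We show that $\Sel_Q(W)$ vanishes after enlarging $Q$.

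Let $0\ne\xi\in\Sel_Q(W)$. The group $\Gamma^0_Q$ acts on $W(1)^{\Gamma'_Q}$ through $\varepsilon$, so by inflation-restriction $\xi|_{\Gamma'_Q}\neq0$. Thus $\xi$ gives a nontrivial first order deformation of one of the absolutely irreducible blocks of $\rho_B|_{\Gamma_Q'}$, cut out by a central idempotent $e\in W$. Such a deformation has nonconstant trace, so ${\rm tr}(e\xi(\sigma)\rho_B(\sigma))\neq0$ for some $\sigma\in\Gamma'_Q$. This condition is open, and by Lemma \ref{image} we may assume that $\rho(\sigma)$ has distinct eigenvalues. As $e\rho_B(\sigma)$ is fixed by $\sigma$, we have $\xi(\sigma)\notin(\sigma-1)W$. By Chebotarev's theorem $\sigma$ is the Frobenius of a new auxiliary prime $q$. Then $\Sel_{Q\cup\{q\}}(W)$ is a subspace of $\Sel_Q(W)$ which does not contain $\xi$, and we iterate.

Now (i) follows from (\ref{PT}), since the successive obstructions vanish. For (ii), the relative tangent space at $y$ is $H^1_S(W)$. Formula (\ref{GW}) also holds over $L((s))$: apply it to $\ad\rho_B/s^k$, divide by $k$ and let $k\to\infty$, noting that all terms are given by finitely many linear equations over $B$. So this tangent space has dimension $g_{Q'}$, which is the assertion.
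\end{proof}

\subsection{Patched modules}\label{modules}

We patch overconvergent forms with coefficients in category $\Oc$.

Let $\mathfrak g:=\prod_{\tau\in\Sigma}\mathfrak{gl}_n$. In $\prod_{v\in S_p}\GL_n(F_v^+)$, let $T$ be the diagonal torus, $T^0$ its maximal compact subgroup, $T^+$ the monoid contracting the upper unipotent matrices, and $I$ the group of integral matrices which are upper triangular modulo $p^2$. Let $\Delta_Q:=\Z_p^{n|Q|}$. It surjects onto the $p$-part of $\prod_q(k(q_N)^\times)^n$. Let $\Omega_Q$ be the completed local ring, at the trivial character, of the space of characters of $T^0\times\Delta_Q$. We write $\kappa$ for the universal character, extended trivially to chosen uniformizers, and $h=(h_{\tau,i})$ for its derivative.

Let $A$ be an artinian quotient of $\Omega_Q$, or the ring of a small closed polydisc centered at the trivial character. We consider finitely generated $U(\mathfrak g)\otimes A$-modules $M=\bigoplus_\mu M_\mu$ with locally nilpotent action of the upper nilpotent subalgebra, where $\mu$ runs over the algebraic weights and the Cartan subalgebra acts on $M_\mu$ by $\mu+h$. We let $T\times\Delta_Q$ act on $M_\mu$ by $\mu\kappa$. Let $\widehat M$ be the Banach completion of $M$ along a finitely generated $U(\mathfrak g_{\Oc_L})\otimes A^\circ$-lattice, where $A^\circ$ is a noetherian ring of definition containing the $h_{\tau,i}$ and the values of $\kappa$. The functor $M\mapsto\widehat M$ is exact by the Artin--Rees lemma. The action of $\mathfrak g$ exponentiates, so that $I$, $(T^+)^{-1}$ and $\Delta_Q$ act on $\widehat M$.

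For $w\in\mathfrak S_n^\Sigma$ we write $M_w$ for the Verma module over $\Omega_Q$ of highest weight:
$$(k_{\tau,w_\tau(i)}+i-1+h_{\tau,i})_{\tau,i}.$$
Given $\tau$ such that $w_\tau$ is increasing on $[a,b]$, we write $M_w^{[a,b]}$ for the parabolic Verma quotient of $M_w$ attached to this block at $\tau$. It is flat over $\Omega_Q/(h_{\tau,a}=\dots=h_{\tau,b})$. Finally $L(\lambda)=\bigotimes_\tau L(\lambda_\tau)$ is the finite dimensional simple quotient of $M_1$.

Let $U_0(Q_N)\subset U^p$ be the subgroup which is Iwahori at $Q_N$. A finite $\Oc_L[I\times\Delta_Q]$-module $W$ is a $U_0(Q_N)I$-module for almost all $N$. Let $S_N(W)$ be the $\overline\rho$-part of the Pontryagin dual of:
$${\rm Hom}_{U_0(Q_N)I}\big(W,\mathcal C^\infty(G(F^+)\backslash G(\mathbb A^\infty_{F^+}),L/\Oc_L)\big).$$
For a stable lattice $\widehat M^\circ$ we set:
$$\Sc_Q(M):=\Big(\varprojlim_m\ \varinjlim_{W\subset\widehat M^\circ/p^m}\ {\prod_N}^{\rm ultra}S_N(W)\Big)[1/p],$$
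where $W$ runs over the finite submodules. Since $U^p$ is sufficiently small, $\Sc_Q(M)$ is functorially a direct summand of $\mathbb B_Q\widehat\otimes_L\widehat M$, for a Banach space $\mathbb B_Q$ independent of $M$. In particular $\Sc_Q$ is exact.

Choose a finitely generated profinite group $\widetilde\Gamma$, with maps from the $\Gc_{F_v^+}$ ($v\in S_p$) and with compatible surjections onto the image of $\Gc_F$ in $G_N$ for all $N$. A free product will do. The pullback of $\overline\rho$ is the same for almost all $N$, and we let $R^{\rm ps}$ be its pseudodeformation ring, which is noetherian (\cite{Ch2}). It acts on $\Sc_Q(M)$ by operators of norm $\leq1$. We also have the Hecke operators $U_t$ ($t\in T^+$), and the invertible operators $U_{q,i}$ given by the diagonal torus at $q_N$. Let $\mathbb H$ be the commutative $L$-algebra on all these operators, and let $\mathfrak n$ be its maximal ideal determined by $\rho$, the $\varphi_{v,i}$ and the $\alpha_{q,i}$. For $A$ artinian we define:
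$$\Mc_Q(M):=\Sc_Q(M)[\mathfrak n^\infty].$$

\begin{prop}\label{exact}
(i) The space $\Mc_Q(M)$ is finite dimensional and $\Mc_Q$ is exact.\\
(ii) If $Q\subset Q'$ and $\Delta_{Q'\setminus Q}$ acts trivially on $M$, then $\Mc_{Q'}(M)\cong\Mc_Q(M)$.\\
(iii) Let $M$ be $M_w$ or $M_w^{[a,b]}$, and let $M_V$ be the same family over a small enough polydisc $V$. Then $\Sc_Q(M_V)$ has an $\mathbb H$-equivariant direct summand $\Mc_V$ which is finite free over $\Oc(V)$ and specializes to $\Mc_Q(M\otimes A)$ over each artinian quotient $A$ at the center.
\end{prop}
\begin{proof}
Assume first $A=L$. We show by induction on $|Q|$ that $\Mc_Q(M)$ is finite dimensional and is the image of a projector $e_0$ which is a limit in norm of elements of $1+\mathfrak n$. For $Q=\emptyset$ this is Riesz theory, because $U_t$ is compact for $t$ strictly contracting.

Let $Q'=Q\cup\{q\}$. Modulo $p^m$ and for almost all $N$, the Iwahori--Hecke algebra at $q_N$ is the group algebra of $\Z^n\rtimes\mathfrak S_n$. So $C\rtimes\mathfrak S_n$ acts on $\Sc_{Q'}(M)$, where $C:=L[U_{q,i}^{\pm1}]$, and the $\mathfrak S_n$-invariants are $\Sc_Q(M)$. Let $\mathfrak D$ be a power of the discriminant for which there are $a_j,b_j\in C$ with $\sum_ja_jb_j=\mathfrak D$ and $\sum_ja_j\sigma(b_j)=0$ for $\sigma\ne1$. The multiplication map:
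$$C\otimes_{C^{\mathfrak S_n}}\Sc_Q(M)\longrightarrow\Sc_{Q'}(M)$$
and the bounded map $f\mapsto\sum_ja_j\otimes\sum_\sigma\sigma(b_jf)$ compose to $\mathfrak D$ in both orders. Now $\mathfrak D\notin\mathfrak n$, and $C$ is \'etale over $C^{\mathfrak S_n}$ at $(\alpha_{q,i})$. This gives (ii), for any artinian $A$. By induction a projector as required exists on the source. Multiply its approximants by an element of $\mathfrak D\mathbb H$ which is $1$ modulo a large power of $\mathfrak n$. They then converge on $\Sc_{Q'}(M)$ as well, which completes the induction.

In particular some $u\in\mathfrak n$ is nilpotent on $\Mc_Q(M)$ and bijective on a complement. This property of $u$ passes to extensions, and the resulting decomposition is functorial. By d\'evissage we get (i).

For (iii), write $\widehat M_V=\widehat M_0\widehat\otimes\Oc(V)$, where $M_0$ is the central fiber, and choose $u'\in\mathbb H$ very close to $e_0$ on $\Sc_Q(M_0)$. For $V$ small, $u'$ is close to $e_0\otimes1$. Newton's iteration then produces an idempotent which is a limit of polynomials in $u'$ and is still close to $e_0\otimes1$. Its image $\Mc_V$ is isomorphic to that of $e_0\otimes1$.
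\end{proof}

Let $E$ be the affinoid, finite over $V$, defined by the image of $\mathbb H\otimes\Oc(V)$ in ${\rm End}(\Mc_V)$. For $V$ small the generators of the maximal ideal of $R^{\rm ps}$ are topologically nilpotent on $E$, so $R^{\rm ps}\to\Oc(E)$ is continuous. The same holds for the action on any $\Mc_Q(M)$. The resulting pseudocharacter ${\rm tr}$ factors through the image of $\widetilde\Gamma$ in $\Gamma_Q$. Indeed, for $\gamma$ in the kernel and almost all $N$, ${\rm tr}(\gamma\gamma')-{\rm tr}(\gamma')$ acts on the $S_N(W)$ as an element of any prescribed power of the maximal ideal. Since $\rho$ is absolutely irreducible, ${\rm tr}$ comes from a unique polarized deformation of $\rho$, which extends over $E$ after shrinking $V$.

By \cite[\S2.2.5]{ACC}, the characters of $D_q$ in this deformation are given by the $U_{q,i}$ and by $\kappa|_{\Delta_Q}$. The $U_t$ and $\kappa|_{T^0}$ define, after the shift $\imath_v$, deformations $\chi_{v,i}$ of the $\unr(\varphi_{v,i})$. For $M$ finitely generated over $U(\mathfrak g)\otimes\Omega_Q$ we define $\Mc_Q(M)$ by passing to the limit over the artinian quotients. From now on we adjoin the framing variables to $\Omega_Q$ and to $\Mc_Q(M)$. We obtain a morphism:
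$$\Omega_Q\longrightarrow{\bf R}_Q:=R_Q\widehat\otimes\widehat{\bigotimes}_{v\in S_p}R_{\chi_v},\qquad e_Q:=\dim\Omega_Q=n|\Sigma|+n|Q|+n^2(|S|+|\Sigma|),$$
and an exact functor $\Mc_Q$ with values in ${\bf R}_Q$-modules finite over $\Omega_Q$. By exactness, if $M$ is flat over a quotient of $\Omega_Q$, then $\Mc_Q(M)$ is free over that quotient.

For $Q=\emptyset$ we recover the dual of the usual spaces of overconvergent forms (see \cite{Lo} for the comparison with Jacquet modules). So $\Mc_\emptyset(M_w)\neq0$ for the $w$ attached to $\delta$. The central fiber of $M_w$ embeds in that of $M_1$. Hence the support:
$$Y_Q:={\rm Supp}\,\Mc_Q(M_1)\subset\Spec{\bf R}_Q$$
is nonempty. Each of its irreducible components is finite and surjective over $\Spec\Omega_Q$, and by Proposition \ref{exact}(ii):
\begin{equation}\label{control}
Y_{Q'}\cap\Spec{\bf R}_Q=Y_Q\qquad(Q\subset Q').
\end{equation}

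\subsection{Local-global compatibility}

We relate the patched modules to the schemes $Z_{\rho_v}$.

The next lemma replaces Kisin's rings when $\overline\rho$ is reducible (compare \cite{ACHTW}).

\begin{lemm}\label{closed}
Fix $v\in S_p$ and weights ${\bf k}'$. Consider the pairs $(\rho',P)$, where $\rho'$ is an absolutely irreducible closed point of $\Spec R^{\rm ps}[1/p]$ which is semi-stable at $v$ of weights ${\bf k}'$, and $P$ is the characteristic polynomial of Frobenius on $\WD(\rho'_v)$. Let $\mathcal Z\subset\Spec R^{\rm ps}[1/p]\times\mathbb A^n$ be their reduced Zariski closure. Then every absolutely irreducible closed point of $\mathcal Z$ is such a pair.
\end{lemm}
\begin{proof}
Let $\Spec B$ be the normalization of a component of the closure of these $\rho'$ in $\Spec R^{\rm ps}$. The quotient $\mathcal A$ of $B[\widetilde\Gamma]$ by the kernel of the trace form is finite over $B$, and it embeds in the product of the matrix algebras of the $\rho'$. By compactness, its finite quotients are quotients of lattices in semi-stable representations of $\Gc_{F_v^+}$ with weights in a fixed interval. A lattice all of whose finite quotients have this property is semi-stable (\cite{Li}). So all absolutely irreducible closed points of $B[1/p]$ are semi-stable at $v$.

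These points form a dense Zariski-open subset of the rigid generic fiber of $B$, which is normal and connected. On this subset $\mathcal A$ is a vector bundle with fibers $\rho'^{\oplus n}$. By \cite{BeCo} the weights are constant there and the coefficients of $P$ are analytic. They are bounded by weak admissibility. Hence they extend to the generic fiber and belong to $B[1/p]$ (\cite[\S7.3]{dJ}). Thus $\mathcal Z$ is the union of the images of the $\Spec B[1/p]$ under finite maps, and the lemma follows.
\end{proof}

\begin{prop}\label{LG}
(i) For $v\in S_p$, the ring $R_{\rho_v}\widehat\otimes R_{\chi_v}$ acts on $\Mc_Q(M_w)$ through the scheme-theoretic image of $Z_{\rho_v}$. The eigenvalue of $\nu_\tau$ on $\Hc_\tau^{w_\tau(i)}/\Hc_\tau^{w_\tau(i)+1}$ acts as $h_{\tau,i}$.\\
(ii) On the support of $\Mc_Q(M_w^{[a,b]})$ we have $\dim\ker(\nu_\tau-h_{\tau,a})\geq b-a+1$.\\
(iii) The generic points of $Y_Q$ map to regular points of $\Spec R^p$.
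\end{prop}
\begin{proof}
Let $M$, $V$ and $E$ be as above, with $V$ so small that $\rho_E$ is everywhere absolutely irreducible and that a strictly contracting $U_t$ is invertible on $E$. Consider the points $\kappa_0\in V$ at which the highest weight is an algebraic dominant character $\mu$ of $T^0$, very far from all walls except those of the block $[a,b]$. They are Zariski-dense in $V$.

The kernel of $M_{\kappa_0}\to L(\mu)$ is generated by Verma modules of highest weights $s_\alpha\cdot\mu$ with $\langle\mu,\alpha^\vee\rangle$ large. The operator $U_t$ has very small norm on their $\Sc_Q$, whereas $U_t^{-1}$ is bounded on $E$. So the fiber of $\Mc_V$ at $\kappa_0$ is a quotient of $\Sc_Q(L(\mu)\otimes\kappa_0|_{\Delta_Q})$. Any relation in $\mathbb H$ which holds on the classical forms of weight $\mu$ at all our levels therefore holds on this fiber.

On classical forms, a fixed power of $U_t$ maps level $I$ to Iwahori level. There $R^{\rm ps}$ and the symmetric functions of the Hecke operators at $v$ act on each automorphic representation by scalars, which give a semi-stable representation and its Frobenius polynomial (\cite{Ca}). Hence the product of the ideal of $\mathcal Z$, the ideal of the reducible locus and a power of $U_t$ kills the fiber. It follows that the finite algebra $A$ generated by $\mathbb H$ on the fiber defines an $A$-point of $\mathcal Z$.

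(i) Here $\mu$ is far from all walls, so the roots of $P$ have widely different valuations. A small affinoid neighbourhood in $\mathcal Z$ of a point of $\Spec A$ carries a representation and an ordering of the roots of $P$ which extend those over $A$. By Lemma \ref{closed} all its points are semi-stable, hence crystalline by the condition on valuations, hence in $\Xtri$ (\cite[\S2.2]{BHS2}). Being reduced, it maps to $\Xtri$. So the ideal of $\Xtri$ kills a Zariski-dense set of fibers of the free module $\Mc_V$, and therefore kills $\Mc_V$. We conclude by Proposition \ref{local}(iii) and the description of the Sen weights on $\Xtri$ (\cite[Prop.2.9]{BHS1}).

(ii) Fix $c>\max_i|k_{\tau,i}|$ and consider on $E$ the cokernel of $\nabla-h_{\tau,a}$ on the $\tau$-part of $t^{-c}D^+_{\rm dif}/t^cD^+_{\rm dif}$. This is a coherent sheaf. Up to a cyclotomic extension of scalars, its completion at the center is ${\rm coker}(\nu_\tau-h_{\tau,a})$. The points above $\kappa_0$ are de Rham and have the integers $k_{\tau,w_\tau(i)}+h_{\tau,a}$, $a\le i\le b$, among their weights. So the cokernel has rank $\geq b-a+1$ at a Zariski-dense set of points, hence everywhere.

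(iii) Each component of $Y_Q$ contains a component of $Y_\emptyset$, by Proposition \ref{exact}(ii) and Krull's theorem. So we may assume $Q=\emptyset$. The points above $\kappa_0$ are then classical with cuspidal base change. Their local components are generic, so they are smooth points of the local lifting rings (\cite{Ca}, \cite[Lem.1.3.2]{BLGGT}).
\end{proof}

\section{Mixed points on the patched eigenvariety}\label{mixedsec}

We prove that $\rho$ is automorphic under a combinatorial condition on $(\rho,\delta)$ (Theorem \ref{mixedclass}).

\subsection{Good points}\label{good}

We state the condition and show that it makes Proposition \ref{TW} available in small codimension. Set $c_0:=n^2|S_p|$.

\begin{defi}\label{mixed}
The point $(\rho,\delta)$ is \emph{mixed} if $|\Sigma_v|>c_0$ for all $v\in S_p$ and if some $v_0\in S_p$ has the following property. Let $A$ be a nonzero proper subrepresentation of $\rho|_{\Gamma^0}$, and let $J\subset\{1,\dots,n\}$ be such that $(\varphi_{v_0,i})_{i\in J}$ are the Frobenius eigenvalues of $A$ at $v_0$. Then for more than $c_0$ embeddings $\tau\in\Sigma_{v_0}$, the set of $\tau$-weights of $A$ differs from $\{k_{\tau,i},\ i\in J\}$.
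\end{defi}

We assume in all of \S\ref{mixedsec} that $(\rho,\delta)$ is mixed. Let $Z_Q$ be the fiber product over $\Spec R_Q$ of the pullbacks of the $Z_{\rho_v}$, and let $Z_{Q,w}$ be the inverse image of $\prod_\tau X_{w_\tau}$. Let $\widetilde R^p$ be the normalization of $R^p$. We write $\Zt_Q$ and $\Zt_{Q,w}$ for the base changes to $\widetilde R^p$, and $\pi$ for the proper maps to $\Spec{\bf R}_Q$.

Above the locus which is separated at every $v$, the scheme $Z_Q$ is closed in $\Spec{\bf R}_Q$ and:
\begin{equation}\label{support}
\Mc_Q(M_w)\text{ is a coherent sheaf on }Z_{Q,w}.
\end{equation}
Indeed, by Proposition \ref{LG}(i) it is a sheaf on $Z_Q$, the ideal of $Z_{Q,w}$ kills it once the $h_{\tau,i}-h_{\tau,j}$ are inverted, and it is free over $\Omega_Q$.

We say that $\tau$ is \emph{regular} at a point if the $h_{\tau,i}$ are distinct there. A point of $\Zt_{Q,1}$ is \emph{good} if at most $c_0$ embeddings are not regular at it. This holds if its image in $\Spec\Omega_Q$ has codimension $\leq c_0$. At a good point we can choose a regular $\tau_v\in\Sigma_v$ for each $v$. In particular good points are separated.

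\begin{prop}\label{smooth}
Let $z\in\Zt_{Q,1}$ be good and let $\Sigma':=\Sigma\setminus\{\tau_v,\ v\in S_p\}$. There is $Q'\supset Q$, depending only on $\pi(z)$, such that $\Zt_{Q'}\to\Spec\widetilde R^p\times X^{\Sigma'}$ is regular at $z$. Every $\Zt_{Q',w}$ containing $z$ is then normal at $z$, and its component through $z$ has dimension $e_{Q'}$.
\end{prop}
\begin{proof}
We first show that $\rho_z|_{\Gamma'_Q}$ is absolutely irreducible. Let $B$ be the quotient of ${\bf R}_Q$ by the prime $\pi(z)$. By Lemma \ref{image}, some element of $\rho_B(\Gamma'_Q)$ is diagonal over $B$ with residually distinct eigenvalues. The representation $\rho_z|_{\Gamma'_Q}$ is semi-simple by Clifford's theorem. If it is not absolutely irreducible, it thus commutes with a diagonal idempotent $e\neq0,1$ of $M_n(B)$. A conjugate of $e$ under $\Gamma_Q^0$ is again a diagonal idempotent, and by Lemma \ref{image} it has the same reduction. So $e$ commutes with $\Gamma^0_Q$, and in particular with the decomposition group at $v_0$. Let $A$ be the image of the reduction of $e$.

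Now $e$ acts on $D_{\rm pdR}$ at $v_0$. The flag $\Fc_\bullet$ at $z$ shows that there is a set $J$ such that every $\lambda\in\Lambda$ has eigenvalues $(\chi_i(\lambda))_{i\in J}$ on the image of $e$. Reducing modulo $\mathfrak m_B$, we see that $A$ has Frobenius eigenvalues $(\varphi_{v_0,i})_{i\in J}$. Taking $\lambda=\nu_\tau$ gives the eigenvalues $(h_{\tau,i})_{i\in J}$. Since $z$ maps to $X_1$, the Hodge flag shows that these eigenvalues are also the $h_{\tau,i}$ for which $k_{\tau,i}$ is a weight of $A$. So for every regular $\tau\in\Sigma_{v_0}$ the weights of $A$ are $(k_{\tau,i})_{i\in J}$. This contradicts Definition \ref{mixed}.

Choose $Q'$ as in Proposition \ref{TW}(ii). By the Jacobian criterion, $\Spec R_{Q'}\to\Spec R^{\rm loc}$ is regular at the image of $z$, and the $f_i$ form a regular sequence on the fiber. Where $\tau_v$ is regular, the factor $X$ at $\tau_v$ is the disjoint union of the $X_w$, each of which is open in $\gt$. The regularity therefore follows from Proposition \ref{local}(ii). Normality ascends along regular morphisms. As $X_w\to\gt$ is birational, the dimension is:
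\begin{equation}\label{count}
n^2|S\setminus S_p|+\sum_{v\in S_p}\Big(n^2(1+|\Sigma_v|)+|\Sigma_v|\tfrac{n(n+1)}2\Big)+g_{Q'}=e_{Q'}.\qedhere
\end{equation}
\end{proof}

\subsection{Connectedness}\label{conn}

We propagate automorphy through good points.

\begin{theo}\label{RT}
For every $Q$ there is a local factor of $\widetilde R^p$ such that the part of $\Zt_{Q,1}$ above it maps into $Y_Q$.
\end{theo}
\begin{proof}
By Proposition \ref{LG}, a generic point of $Y_Q$ has exactly one preimage in $\Zt_Q$, and this preimage lies in $\Zt_{Q,1}$. We call its closure an \emph{automorphic} subset.

Consider the completed local ring of $\Zt_{Q,1}$ at a closed point. By Proposition \ref{local}(ii) and (\ref{pres}), it is the quotient of a power series ring over a completed local ring of $\Spec\widetilde R^p\times X_1^\Sigma$ by some number $c$ of equations. This power series ring is normal, hence a domain, and by (\ref{count}) it has dimension $e_Q+c$. So all components of $\Zt_{Q,1}$ have dimension $\geq e_Q$. By Grothendieck's theorem (\cite[XIII, Th.2.1]{SGA2}), any two components through the closed point are joined by a chain of components in which consecutive members meet in dimension $\geq e_Q-1$. The closed fiber of $Z_{Q,1}$ is that of $Z_Q$, because $X_1$ contains the locus $\nu=0$. By Lemma \ref{arc}(i), such chains therefore join any two components above the same factor of $\widetilde R^p$.

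We claim that if a good point $z$ lies on an automorphic subset $\mathcal C$, then every component $\mathcal C_1$ of $\Zt_{Q,1}$ through $z$ is automorphic. Take $Q'$ as in Proposition \ref{smooth}. By (\ref{control}) there is an automorphic subset $\mathcal C'$ of $\Zt_{Q',1}$ with $\pi(\mathcal C')\supset\pi(\mathcal C)$. Then $\mathcal C'\supset\mathcal C$, since the generic point of $\pi(\mathcal C)$ has only one preimage. As $\dim\mathcal C'=e_{Q'}$, it is the unique component of $\Zt_{Q',1}$ through $z$, so it contains $\mathcal C_1$. By (\ref{control}) we get $\pi(\mathcal C_1)\subset Y_Q$. Since $\pi$ is finite near $z$ and $\dim\mathcal C_1\geq e_Q$, the set $\pi(\mathcal C_1)$ is a component of $Y_Q$. This proves the claim. Taking for $z$ the generic point, we see that automorphic subsets are components.

Finally, the fibers of $\pi$ have dimension $\leq|S_p|\frac{n(n-1)}2\leq c_0-1$. So an irreducible subset of dimension $\geq e_Q-1$ of an automorphic component has an image of codimension $\leq c_0$ in $\Spec\Omega_Q$, and its generic point is good. Hence automorphy propagates along the above chains.
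\end{proof}

\begin{coro}\label{pointy}
For some $Q$ there is a separated point $y\in Y_Q$ at which all the $\nu_\tau$ vanish.
\end{coro}
\begin{proof}
Take $Q$ as in Proposition \ref{TW}(i). At $v\in S_p$ use the lifts given by Lemma \ref{arc}(ii) for the blocks of $\mathfrak d$, and at $v\in S\setminus S_p$ use the constant lifts. We obtain an $L[[s]]$-point of $\Zt_{Q,1}$ above any given factor of $\widetilde R^p$. Let $y$ be the image of its generic point and apply Theorem \ref{RT}.
\end{proof}

\subsection{Fontaine's operator on the walls}\label{walls}

We extend Proposition \ref{LG}(ii), scheme-theoretically, to roots which are not simple.

We fix $\tau\in\Sigma$, drop it from the notation, and view $\mathfrak S_n$ as the factor of $\mathfrak S_n^\Sigma$ at $\tau$. Let $i<j$ with $w(i)<w(j)$ and let $w':=w\circ(i\,j)$. The Shapovalov element, which is nonzero at every weight of the wall (\cite[\S4.12]{Hu}), gives an exact sequence of flat $\Omega_Q/h_{ij}$-modules:
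\begin{equation}\label{shap}
0\longrightarrow M_{w'}/h_{ij}\longrightarrow M_w/h_{ij}\longrightarrow C_{w,ij}\longrightarrow0.
\end{equation}

\begin{prop}\label{fontaine}
The entries of $\Theta_i=\prod_{l\neq i}(\nu-h_l)$ annihilate $\Mc_Q(C_{w,ij})$.
\end{prop}
\begin{proof}
The module is free over $\Omega_Q/h_{ij}$, so its associated primes have dimension $e_Q-1$. It is enough to work at each of them. Each specializes to a point $y'$ of dimension $\geq e_Q-1-n$ at which $h_1=\dots=h_n=0$. The preimages of $y'$ lie in $\Zt_{Q,w}$ by (\ref{support}), hence in $\Zt_{Q,1}$ by repeated use of Lemma \ref{rankone}, and they are good. By Proposition \ref{exact}(ii) it is enough to prove the statement near $y'$ for a larger set $Q$. So we may assume that Proposition \ref{smooth} holds above $y'$ with $Q'=Q$.

Let $\eta\in\Zt_{Q,w}$ lift an associated prime which specializes to $y'$, and let $z$ be a specialization of $\eta$ above $y'$. For $u\in\mathfrak S_n$ let $\mathcal Y_u$ be the localization of $\Zt_{Q,u}$ at $z$. It is either empty or normal and irreducible. By regularity, Lemma \ref{rankone} holds for the $\mathcal Y_u$ in place of the $X_u$. The generic points of the $\mathcal Y_u$ and of their divisors $h_{ab}=0$ lie above generic points of $\Spec R^p$, so the normalization does not change the local rings there. For reasons of dimension, $\eta$ is a generic point of the divisor $h_{ij}=0$ on $\mathcal Y_w$.

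When $\mathcal Y_u\neq\emptyset$, let $m_u$ be the generic rank of $\Mc_Q(M_u)$ on $\mathcal Y_u$. Let $u'=u\circ(a\,b)$ with $a<b$, $u(a)<u(b)$ and $\mathcal Y_{u'}\neq\emptyset$. Let $\zeta$ be a generic point of the divisor $h_{ab}=0$ on $\mathcal Y_{u'}$. The local rings of $\mathcal Y_u$ and $\mathcal Y_{u'}$ at $\zeta$ are discrete valuation rings with uniformizer $h_{ab}$, and our modules are torsion free over them. So (\ref{shap}) gives:
\begin{equation}\label{length}
{\rm length}\,\Mc_Q(C_{u,ab})_\zeta=m_u-m_{u'}.
\end{equation}
If $b=a+1$, then $C_{u,ab}=M_u^{[a,b]}$, and the length is $0$ by Proposition \ref{LG}(ii) and Lemma \ref{rankone}. Every $u'\neq1$ has a descent, so $m_{u'}=m_1$ whenever $\mathcal Y_{u'}\ne\emptyset$. Thus (\ref{length}) vanishes in all cases. It follows that $\eta\notin\mathcal Y_{w'}$. By Lemma \ref{rankone}, the local ring at $\eta$ of the divisor $h_{ij}=0$ on $\mathcal Y_w$ is a field in which $\Theta_i=0$.
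\end{proof}

\subsection{Classicality of mixed points}\label{ladder}

We show that the point $y$ of Corollary \ref{pointy} is classical, one embedding at a time.

\begin{theo}\label{mixedclass}
If $(\rho,\delta)$ satisfies (a) and (b) of \S\ref{setting} and is mixed, then $\Mc_\emptyset(L(\lambda))\neq0$. In particular $\rho$ is automorphic.
\end{theo}
\begin{proof}
Let $Q$ and $y$ be as in Corollary \ref{pointy}. Write $\Omega_Q=\Omega'[[h]]$. Let $\mathfrak s$ be the prime of $\Omega'$ below $y$ and $L_y$ its residue field. For $M$ over $L[[h]]$, let $\Mc(M)$ be the completion at $y$ of $\Mc_Q(M\otimes_{L[[h]]}\Omega_Q)/\mathfrak s$. This functor is exact, with values in finite $L_y[[h]]$-modules, and $\Mc(M_1)\neq0$. By Proposition \ref{exact}(ii) and Nakayama's lemma it is enough to prove $\Mc(L(\lambda))\neq0$.

Fix $\tau$. At each other embedding $\tau'$, fix either $L(\lambda_{\tau'})$ or the undeformed Verma module of highest weight $\lambda_{\tau'}$. We view $\Mc$ as a functor of the factor at $\tau$, over $L[[h_1,\dots,h_n]]$. By induction it is enough to show that $\Mc(M_1)\neq0$ implies $\Mc(L(\lambda_\tau))\neq0$. The new modules are completions of quotients of the previous ones, so (\ref{support}) and Propositions \ref{LG}(ii) and \ref{fontaine} apply to them. The modules $\Mc(M_u)$ are free over $L_y[[h_1,\dots,h_n]]$. The local ring acting on them carries one triple $(\nu,\Fc_\bullet,\Hc^\bullet)$, with $\nu=0$ at $y$. Let $w$ be of maximal length such that $\Mc(M_w)\neq0$.

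\emph{Step 1: the two flags are in position $w$ at $y$.} Let $\Spec B$ be the normalization of a component of the support of $\Mc(M_w)$. The position is generically $w$ on it. The boundary of a Schubert cell is the support of a Cartier divisor on its closure, so it is enough to check the position at each prime $\mathfrak p$ of height one of $B$. Such a prime contains at most one $h_{ij}$ with $i<j$, and we may assume that it contains one. Over $B_\mathfrak p$ the eigenlines $\ell_l$, $l\ne i,j$, split off, leaving a plane.

If $w(i)>w(j)$, both flags induce on this plane the line $\ell_i$, so the position at $\mathfrak p$ is $w$. If $w(i)<w(j)$, then $\Mc(M_{w\circ(i\,j)})=0$ by maximality. By Proposition \ref{fontaine}, the entries of $\Theta_i/h_{ij}$ then preserve $\Mc(M_w)$, so they lie in $B$. Hence the projector onto $\ell_i$ is defined over $B_\mathfrak p$. The eigenlines therefore stay independent modulo $\mathfrak p$, and the position is again $w$.

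\emph{Step 2: induction on the Levi subgroup.} Let $w_b$ be obtained from $w$ by putting its first $b$ values in increasing order. We prove $\Mc(M_{w_b}^{[1,b]})\neq0$ by induction on $b$. The case $b=1$ is the choice of $w$, and the case $b=n$ gives $\Mc(L(\lambda_\tau))\neq0$.

Let $b\geq2$ and $w([1,b])=\{j_1<\dots<j_b\}$. For $1\le c\le b$, let $u_c\in w\mathfrak S_b$ be increasing on $[1,b-1]$ with $u_c(b)=j_c$. Let $P_c$ be the restriction of $M_{u_c}^{[1,b-1]}$ to the line where $h_l=0$ for $l\neq b$. Let $L_c$ be parabolically induced from the simple $\mathfrak{gl}_b\times\mathfrak{gl}_1^{n-b}$-module with the same highest weight as $P_c/h_b$. The well-known structure of the parabolic Verma modules of $\mathfrak{gl}_b$ of type $(b-1,1)$ (the BGG complex of projective space) gives exact sequences:
$$0\longrightarrow L_{c-1}\longrightarrow P_c/h_b\longrightarrow L_c\longrightarrow0,\qquad L_0:=0.$$
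Since $w_{b-1}$ is one of the $u_c$, some $\Mc(P_c)$ is nonzero. Also $L_b$ is the central fiber of $M_{w_b}^{[1,b]}$. By these sequences it is thus enough to prove:
$$\Mc(P_c)\neq0\ \Longrightarrow\ \Mc(L_c)\neq0.$$

Let $B$ now be the local ring acting faithfully on $\bigoplus_{u\in w\mathfrak S_b}\Mc(M_u)$. By Step 1, the map $\Fc_b\to B^n/\Hc^j$ has the same rank at $y$ as after inverting the $h_{ij}$. Its larger minors vanish, since $B$ is torsion free over $L_y[[h_1,\dots,h_n]]$. So $\Fc_b$ has a basis $e_1,\dots,e_b$ with $\Fc_b\cap\Hc^{j_c}=\langle e_c,\dots,e_b\rangle$, compatibly with base change. Let $\xi:\Fc_b\twoheadrightarrow B$ have kernel $\Fc_{b-1}$. Inverting the $h_{ij}$ and looking at eigenlines, we see that:
\begin{equation}\label{xi}
\xi(e_{c'})\text{ kills }\Mc(M_{u_c})\text{ for }c'>c.
\end{equation}

Assume $\Mc(P_c)\neq0$ and $\Mc(L_c)=0$. Then $\Mc(P_c)/h_b=\Mc(L_{c-1})$ is killed by $\xi(e_c)$. As $\Mc(P_c)$ is free over $L_y[[h_b]]$, it is preserved by $\xi(e_c)/h_b$. Take a point of its support with values in a finite extension of $L_y((h_b))$. At this point:
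$${\rm val}\,\xi(e_c)\geq{\rm val}\,h_b.$$
On the other hand, by Proposition \ref{LG}(ii), $\nu$ is scalar on $\Fc_{b-1}$ at the generic points of the support of $\Mc_Q(M_{u_c}^{[1,b-1]})$. So it vanishes on $\Fc_{b-1}$ at our point, and $\nu|_{\Fc_b}=\xi(\cdot)f$ for a vector $f=\sum_lf_le_l$. The $f_l$ have positive valuation because $\nu=0$ at $y$. The vector $f$ spans the eigenline for the nonzero eigenvalue $h_b$. This is the eigenvalue on $\Hc^{j_c}/\Hc^{j_c+1}$, so $f\in\langle e_c,\dots,e_b\rangle$. By (\ref{xi}) we obtain $h_b=\xi(f)=f_c\,\xi(e_c)$. Hence ${\rm val}\,h_b>{\rm val}\,\xi(e_c)$, a contradiction.
\end{proof}

\section{Proof of the main classicality result}\label{end}

We return to the general setting of the introduction and reduce to Theorem \ref{mixedclass}.

Let $x=(\rho,\delta)\in Y(U^p)$, with $\rho$ irreducible and de Rham of regular weights. By \cite[Th.6.3.13]{KPX}, $\delta$ is locally algebraic and $\WD(\rho_v)$ has a stable flag whose graded pieces are the smooth parts of the $\delta_{v,i}$. The eigenvariety is locally finite and surjective over weight space, and points of small slope are classical. So $x$ is the limit of a sequence of classical points $x_m=(\rho_m,\delta_m)$ which are defined over a fixed finite extension of $L$, have the same smooth part on $T^0$ as $x$, and have gaps between weights tending to infinity. For $m$ large, $\rho_m$ is irreducible, so it comes from a cuspidal representation of $\GL_n(\mathbb A_F)$. It is potentially crystalline because its Frobenius slopes are far apart. At each place prime to $p$, the semi-simplification of its restriction to inertia is eventually constant.

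\subsection{Automorphy}

We construct a mixed point from $x$.

\begin{theo}\label{automorphy}
The representation $\rho$ comes from a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\mathbb A_F)$.
\end{theo}
\begin{proof}
By \emph{base change} we mean composing $F$ with a solvable totally real extension of $F^+$ over which the representation at hand stays irreducible. Finitely many local extensions can be prescribed (\cite[Lem.4.1.2]{CHT}). Automorphy is insensitive to base change and to twists, and it descends through cyclic inductions (\cite{AC}, \cite[\S2.2]{BLGGT}).

After a first base change there is $v_0\in S_p$ such that $F^+_{v_0}$ strictly contains a field $K$ whose Galois group lies in the group $\Gamma^0$ of the original $\rho$. Choose $\tau_1\neq\tau_2$ in $\Sigma_{v_0}$ which agree on $K$. Then:
\begin{equation}\label{same}
\text{a subspace of $\rho$ stable under an open subgroup has the same weights at $\tau_1$ and $\tau_2$.}
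\end{equation}

Let $M/F$ be a cyclic base change of degree $n$ in which the $p$-adic places split. Let $\psi$ be a de Rham character of $\Gc_M$ with $\psi\psi^c=\varepsilon^{n-n^2}$, and let $\psi_1,\dots,\psi_n$ be its conjugates. Taking $\psi=\varepsilon^{(n-n^2)/2}\theta/\theta^c$, we can choose the weights $m_{\tau,j}$ of the $\psi_j$ freely, up to parity. We require that:
\begin{enumerate}
\item[(1)] $|m_{\tau,j}-m_{\tau,j'}|>k_{\tau,1}-k_{\tau,n}$ for all $\tau$ and all $j\neq j'$;
\item[(2)] $m_{\tau_1,1}>\dots>m_{\tau_1,n}$ and $m_{\tau_2,2}>\dots>m_{\tau_2,n}>m_{\tau_2,1}$;
\item[(3)] the sums $\sum_{\tau\in\Sigma_{v_0}}m_{\tau,j}$ are so far apart that the $\rho\otimes\psi_j$ have no Frobenius slope in common at $v_0$.
\end{enumerate}
By (1) and Mackey's criterion, $\rho^*:=\rho\otimes{\rm Ind}_{\Gc_M}^{\Gc_F}\psi$ is irreducible with regular weights. It is enough to prove that it is automorphic.

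We make a second base change, after which $F/F^+$ is unramified and $[F^+:\Q]$ is even, $\rho$ and ${\rm Ind}\,\psi$ are semi-stable at $p$, the $p$-adic decomposition groups lie in the group $\Gamma^0$ of $\rho^*$, and the ramification of the $\rho_m^*:=\rho_m\otimes{\rm Ind}\,\psi$ outside $p$ is unipotent and confined to a finite set of split places. We then make a third one, cyclic of prime degree $>n^4|S_p|$, in which the $p$-adic places are inert. It does not change $|S_p|$.

For $m$ large, $\rho_m^*$ is irreducible, crystalline, regular and automorphic. By \cite[Th.5.4, Th.5.9]{La} it comes from a definite unitary group $G^*$ in $n^2$ variables, with a tame level which satisfies (a) of \S\ref{setting} and is independent of $m$. The components at $p$ are irreducible unramified principal series, so every ordering of the Frobenius eigenvalues gives a point of the eigenvariety. At $v\in S_p$, let $b_j$ be the Frobenius eigenvalue of $\psi_j$, and let ${\bf m}_{(j)}$ be the $j$-th largest weight of ${\rm Ind}\,\psi$ at each embedding. Since the gaps between the weights of $\rho_m$ are large, we get a point $(\rho_m^*,\delta_m^*)$ with:
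$$\delta^*_{m,(i-1)n+j}=\delta_{m,i}\,z^{{\bf m}_{(j)}}\unr(b_j),$$
where $\delta_{m,i}$ is composed with the norm. These points converge. The limit $(\rho^*,\delta^*)$ lies on the eigenvariety of $G^*$, and its ordering of eigenvalues is $\varphi^*_{(i-1)n+j}=\varphi_ib_j$.

It remains to check that this point is mixed. Let $A$ and $J$ be as in Definition \ref{mixed}. On a small open subgroup $\rho^*$ is multiplicity free, so $A=\bigoplus_jA_j\otimes\psi_j$ with $A_j\subset\rho$. By (\ref{same}), the weights of $A_j$ above $\tau_1$ and above $\tau_2$ are indexed by the same set $J_j\subset\{1,\dots,n\}$. Suppose that the weights of $A$ are indexed by $J$ at one embedding above $\tau_1$ and at one above $\tau_2$. By (1) and (2), with $J_{n+1}:=J_1$:
$$J=\{(a-1)n+i,\ i\in J_a\}=\{(a-1)n+i,\ i\in J_{a+1}\}.$$
So all the $J_a$ are equal to one nonempty proper subset $J_0$. The eigenvalues indexed by $J$ are then the $\varphi_ab_i$ with $i\in J_0$. But every $A_j$ is nonzero, so the eigenvalues of $A$ involve every $b_j$. This contradicts (3). Hence the weights of $A$ differ from those indexed by $J$ at all embeddings above $\tau_1$, or at all embeddings above $\tau_2$. In either case there are more than $n^4|S_p|$ of them. So $(\rho^*,\delta^*)$ is mixed, and Theorem \ref{mixedclass} applies.
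\end{proof}

\subsection{The refinement and the tame level}

We pass from the automorphy of $\rho$ to the classicality of $x$.

We use two facts from \cite[Th.1.6.1, Th.1.7.1]{KMSW}. First, a tempered packet of $G(F_v^+)$ consists of the constituents of the representations induced from a discrete packet of a Levi subgroup. Second, every member of the global packet of a cuspidal parameter is automorphic.

\begin{theo}\label{main}
If $x$ is strictly dominant, then $x$ is classical.
\end{theo}
\begin{proof}
Let $\Pi$ be given by Theorem \ref{automorphy}. Its weight is that of $x$. By \cite{Ca} it is tempered and compatible with $\rho$ at all finite places. We have to find suitable members of its local packets.

Let $v\in S_p$. The representation $\Pi_v$ is an irreducible induction of twisted Steinberg representations, and the characters in its Jacquet module are the shuffles of the corresponding segments. The smooth part of $\delta_v$ comes from a stable flag of $\WD(\rho_v)$, so it is such a shuffle by the argument for (\ref{shuffle}).

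Let $v\nmid p$. The component at $v$ of the automorphic representation of $x_m$ is tempered and has $U_v$-fixed vectors. Passing to a subsequence, it is a constituent of ${\rm Ind}(\sigma\otimes\eta_m)$, for a fixed discrete series $\sigma$ of a Levi subgroup and unramified characters $\eta_m$. The Frobenius eigenvalues of $\rho_m$ converge, so we may assume that $\eta_m$ converges $p$-adically to some $\eta$. Let $(r,N)$ be the Weil--Deligne representation attached to $\sigma\otimes\eta$. Then $\WD(\rho_v)^{\rm F\text{-}ss}=(r,N')$, with ${\rm rk}\,N'^j\leq{\rm rk}\,N^j$ for all $j$ by semicontinuity.

Since $(r,N')$ is pure, the powers of $N'$ have the largest possible rank on each weight space of $r$. The same therefore holds for $N$. So $(r,N)$ is pure, and hence isomorphic to $(r,N')$ (\cite[Lem.1.4]{TY}). Thus $\eta$ is unitary, and all constituents of ${\rm Ind}(\sigma\otimes\eta)$ lie in the packet of $\Pi$ at $v$. The dimension of the $U_v$-invariants of this induced representation does not depend on $\eta$, so one constituent has $U_v$-fixed vectors. The product of these local representations is automorphic, and $x$ is classical.
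\end{proof}

\begin{rema}\label{counter}
{\rm Theorem \ref{main} fails for reducible $\rho$, by the endoscopic mechanism found by Ludwig for inner forms of ${\rm SL}_2$ (\cite{Lu}). Take $n=2$, $p$ totally split in $F$, and $(F,G,U^p)$ as in (a) of \S\ref{setting}. Let $\psi_1,\psi_2$ be crystalline characters, unramified at inert places, with $\psi_i\psi_i^c=\varepsilon^{-1}$ and weights $m_{\tau,1}\neq m_{\tau,2}$. Take $U^p$ small enough at the split places. By the multiplicity formula, $\psi_1\oplus\psi_2$ is classical of level $U^p$ exactly when the number of $\tau$ with $m_{\tau,1}<m_{\tau,2}$ has a certain parity, which depends only on $G$ and $U^p$. Start from the wrong parity. Let $\theta$ be a crystalline character, unramified outside $p$, with $\theta\theta^c=1$ and with a single nonzero weight in $\Sigma$, of suitable sign. For $m$ large, $(\psi_1\theta^{m!},\psi_2)$ has the right parity, and the ordinary points of these pairs converge to a point $(\psi_1\oplus\psi_2,\delta')\in Y(U^p)$. Its strictly dominant companion also lies on $Y(U^p)$, since the exactness of $\Mc_\emptyset$ does not use irreducibility. This companion is crystalline and not classical. We do not determine which reducible de Rham points are classical.}
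\end{rema}

\begin{thebibliography}{99}
\bibitem{ACHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem{BeCo} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
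\bibitem{BHS1} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem{BHS2} C. Breuil, E. Hellmann, B. Schraen, \emph{Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017), arXiv:1510.01222.
\bibitem{BHS3} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Ch1} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011).
\bibitem{Ch2} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Notes 414 (2014).
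\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Em} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}.
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{Ha} M. Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, Progr. Math. 270 (2009).
\bibitem{He} Y. He, \emph{Companion points and locally analytic socle conjecture for Steinberg case}, arXiv:2401.13242.
\bibitem{HHS} E. Hellmann, V. Hernandez, B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, arXiv:2406.01129.
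\bibitem{Ho} G. Horrocks, \emph{Fixed point schemes of additive group actions}, Topology 8 (1969).
\bibitem{Hu} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\Oc$}, AMS (2008).
\bibitem{Ji} Y. Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426; \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.
\bibitem{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Ki} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
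\bibitem{La} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press (2011).
\bibitem{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem{Lo} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011).
\bibitem{Lu} J. Ludwig, \emph{$L$-indistinguishability on eigenvarieties}, J. Inst. Math. Jussieu 17 (2018).
\bibitem{Na} K. Nakamura, \emph{Classification of two-dimensional split trianguline representations of $p$-adic fields}, Compos. Math. 145 (2009); \emph{Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu 13 (2014).
\bibitem{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
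\bibitem{Pa1} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{Pa2} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem{Qi} L. Qian, \emph{The local companion points conjecture}, arXiv:2510.00281.
\bibitem{SW} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem{TY} R. Taylor, T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Wu} Z. Wu, \emph{Local models for the trianguline variety and partially classical families}, arXiv:2103.03823.
\end{thebibliography}

\end{document}
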